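# Nonlocal minimal surfaces are real analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hypersurface of class $C^{1,\beta}$, $\beta>s$, whose fractional mean curvature of order $s\in(0,1)$ vanishes is real analytic. The result is local: away from the point considered, the set bounded by the hypersurface need only be measurable. It holds in every dimension, and it extends to prescribed analytic curvature, analytic anisotropic kernels and closed analytic Riemannian manifolds.

## 1. Introduction

Let $N=n+1\ge2$ and $0<s<1$. For a measurable set $E$, put $\sigma_E=1_{E^c}-1_E$. The nonlocal mean curvature of $E$ with respect to a kernel $K$ is
$$H_E(X)=\mathrm{p.v.}\int\sigma_E(Y)K(X,Y)\,dY,\qquad X\in\partial E .$$
For $K=|X-Y|^{-N-s}$, the equation $H_E=0$ is the Euler–Lagrange equation of the $s$-perimeter of Caffarelli, Roquejoffre and Savin [CRS]. Classical minimal surfaces are analytic near their regular points. We prove the same for nonlocal minimal surfaces, which settles the analyticity part of Hilbert's nineteenth problem for the $s$-perimeter.

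### Previous results

Flat minimizers of the $s$-perimeter are $C^{1,\alpha}$ [CRS]. Barrios, Figalli and Valdinoci [BFV] improved this to $C^\infty$. Together with the work of Savin and Valdinoci [SV], this shows that the boundary of a minimizer is $C^\infty$ outside a closed set of dimension at most $N-3$. Lipschitz minimizers are $C^\infty$ (Figalli and Valdinoci [FV]), and so are locally bounded minimizing graphs (Cabré and Cozzi [CC]). See [Di] for a survey. To my knowledge, $C^\infty$ was the best known regularity, and analyticity was open even for curves in the plane.

Regularity beyond $C^\infty$ has been studied for equations with a *given* kernel close to that of the fractional Laplacian. Albanese, Fiscella and Valdinoci [AFV] studied Gevrey regularity for linear equations. Blatt [Bl] proved analyticity for semilinear equations with translation-invariant kernels. These results do not apply to $H_E=0$. Written for a graph, this equation has a kernel that depends on the unknown function, and far away the boundary need not be a graph at all.

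### New results

We consider two settings.

**(a)** $M=\mathbb R^N$ and $K(X,Y)=a\big(\frac{Y-X}{|Y-X|}\big)|Y-X|^{-N-s}$, where $a$ is positive, even and real analytic on the sphere.

**(b)** $(M,g)$ is a closed connected real-analytic Riemannian manifold with heat kernel $h_t$, and
$$K(p,q)=\int_0^\infty h_t(p,q)\,t^{-1-s/2}\,dt .$$
Up to a constant, this is the kernel used by Caselli, Florit-Simon and Serra [CFS]. Here $H_E$ is defined using the Riemannian volume and geodesic balls.

**Theorem 1.** *In either setting, let $E\subset M$ be measurable. Suppose that, within an open set $U$, $E$ is a domain with $C^{1,\beta}$ boundary for some $\beta>s$, with outer unit normal $\nu$. Suppose that*
$$H_E(X)=F(X,\nu(X))\qquad\text{on }\partial E\cap U,$$
*where $F$ is real analytic. Then $\partial E\cap U$ is a real-analytic hypersurface.*

The condition $\beta>s$ is the usual one ensuring that $H_E$ is defined pointwise. The theorem covers nonlocal minimal surfaces, surfaces of constant nonlocal mean curvature, and self-similar solutions of fractional mean curvature flow.

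**Corollary 2.** *Let $K=|X-Y|^{-N-s}$.*

1. *If $E$ minimizes the $s$-perimeter in an open set $U$, then $\partial E\cap U$ is analytic outside a relatively closed set of Hausdorff dimension at most $N-3$, which is empty if $N=2$.*
2. *Let $O\subset\mathbb R^n$ be open, and let $u:\mathbb R^n\to\mathbb R$ be measurable and locally bounded in $O$. If the subgraph of $u$ locally minimizes the $s$-perimeter in $O\times\mathbb R$, then $u$ is analytic in $O$.*
3. *If $O$ is connected, two such functions that agree to infinite order at one point of $O$ agree in all of $O$, whatever their exterior data.*

Both statements follow from a quantitative local theorem. Write $X=(x,x_N)$. Let $B_r\subset\mathbb R^N$ and $D_r\subset\mathbb R^n$ denote balls, centered at $0$ unless indicated, and identify $\mathbb R^n$ with $\{x_N=0\}$. A function $k$ defines a kernel by
$$K(X,Y)=k\Big(\frac{X+Y}2,\,Y-X\Big).$$
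Given $\Lambda\ge1$, we assume that $k$ is smooth on $B_1\times(B_2\setminus\{0\})$ and that, for all multi-indices $\alpha,\mu$,
$$
\begin{gathered}
k(W,-Z)=k(W,Z)\ge\Lambda^{-1}|Z|^{-N-s},\\
|\partial_W^\alpha\partial_Z^\mu k(W,Z)|\le\Lambda^{1+|\alpha|+|\mu|}\,\alpha!\,\mu!\,|Z|^{-N-s-|\mu|}.
\end{gathered}\tag{1}
$$

**Theorem 3.** *Let $s<\beta<1$ and assume (1). Let $u\in C^{1,\beta}(\overline D_1)$ satisfy $u(0)=0$, $\nabla u(0)=0$ and $[\nabla u]_\beta\le\Lambda$, and put $E=\{x_N<u(x)\}$. Let $f$ be holomorphic and bounded by $\Lambda$ on $\{(X,p)\in\mathbb C^N\times\mathbb C^n:|X|,|p|<1/\Lambda\}$. Suppose that*
$$\mathrm{p.v.}\int_{B_1}\sigma_E(Y)K(X,Y)\,dY=f(X,\nabla u(x)),\qquad X=(x,u(x)),\tag{2}$$
*whenever $|X|,|\nabla u(x)|<1/\Lambda$. The principal value may be taken with the balls of any smooth Riemannian metric.*

*Then there is $C=C(N,s,\beta,\Lambda)$ such that $u$ is analytic in $D_{1/C}$ and*
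$$|\partial_e^mu|\le C^m\,m!\quad\text{in }D_{1/C}$$
*for all $m\geq1$ and all unit vectors $e$.*

### Method

The starting point is the argument of Escher and Matioc [EM] for water waves with merely integrable vorticity. They differentiate the equation along a symmetry, horizontal translation, which leaves the rough datum unchanged. All the resulting derivatives solve problems with the same linear part. One Schauder estimate then gives their existence, by difference quotients, and factorial bounds, by induction.

Here the rough datum is the far part of $E$. Translations move it, so we use another symmetry: we slide a small piece of $\partial E$ along itself. This changes the parametrization and leaves $E$ fixed. Localized translations of this kind come from Escher, Prüss and Simonett [EPS], following Angenent's parameter trick [An]. For related partial analyticity results for local equations, see [KN].

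Section 2 puts the scheme of [EM] in abstract form. It needs only an a priori estimate for compactly supported functions. We therefore never solve a nonlocal Dirichlet problem, whose solutions would generally fail to be $C^1$ at the boundary. Section 3 shows that the curvature depends holomorphically on the parametrization. Sections 4 and 5 prove the theorems.

## 2. Factorial bounds from one linear estimate

**Lemma 4.** *Let $\mathcal X,\mathcal Y$ be complex Banach spaces, and let $L:\mathcal X\to\mathcal Y$ be bounded and linear with $\|v\|\le A\|Lv\|$. Let*
$$G:\{t\in\mathbb C^n:|t|<\tau\}\times\{v\in\mathcal X:\|v\|<\kappa\}\to\mathcal Y$$
*be holomorphic, with $\|G\|\le\kappa/(12A)$. Suppose that for every real $t\in D_\tau$ we are given $v(t)$ with*
$$\|v(t)\|<\kappa,\qquad Lv(t)=G(t,v(t)).$$
*Then $v\in C^\infty(D_{\tau/2};\mathcal X)$, and $\|\partial_e^mv(t)\|\le\kappa(72/\tau)^m m!$ there for all $m\ge1$ and all unit vectors $e$.*

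*Proof.* By scaling, assume $A=\tau=\kappa=1$. Then $\|v(t)\|\le1/12$. Give $\mathbb C^n\times\mathcal X$ the maximum norm. At points of norm at most $1/2$, Cauchy's estimate and polarization bound the $j$-linear maps $G_j=D^jG/j!$ by
$$\|G_j\|\le\frac{2^j}{12}\,\frac{j^j}{j!}\le\frac{6^j}{12}.\tag{3}$$

*Smoothness.* By (3), $\|DG\|\le1/2$. So for $t,t'\in D_{1/2}$,
$$\|v(t)-v(t')\|\le\tfrac12\max\{|t-t'|,\|v(t)-v(t')\|\},$$
and $v$ is Lipschitz. The operator $L_t=L-D_vG(t,v(t))$ satisfies $\|w\|\le2\|L_tw\|$, and
$$L_t\,\frac{v(t+he_i)-v(t)}h\longrightarrow(\partial_{t_i}G)(t,v(t))\qquad(h\to0).$$
The difference quotients are therefore Cauchy. Hence $\partial_iv$ exists and
$$L_t\,\partial_iv(t)=(\partial_{t_i}G)(t,v(t)).\tag{4}$$

We claim that if $L_t$ and $y(t)$ are $C^m$ in $t$ and $L_tw(t)=y(t)$, then $w$ is $C^m$. Indeed,
$$L_t\big(w(t')-w(t)\big)=y(t')-y(t)-(L_{t'}-L_t)w(t').$$
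Letting $t\to t'$ proves the case $m=0$. For $m\ge1$, the same identity shows that $\partial_iw$ exists and that $L_t\partial_iw=\partial_iy-(\partial_iL_t)w$. The claim follows by induction.

Applied to (4), the claim shows that $v\in C^m$ implies $v\in C^{m+1}$. Thus $v$ is smooth.

*Factorial bounds.* Fix $t\in D_{1/2}$ and $e$. Let $b_m$ be the $m$-th Taylor coefficient of $h\mapsto(t+he,v(t+he))$ at $0$, and let $a_m$ be its second component. Then $\|b_1\|\le1+\|a_1\|$, and $\|b_m\|=\|a_m\|$ for $m\ge2$. By the chain rule,
$$La_m=\sum_{j=1}^m\ \sum_{\substack{m_1+\dots+m_j=m\\ m_i\ge1}}G_j(b_{m_1},\dots,b_{m_j}).$$
Put $S_0=0$ and $S_m=\sum_{l=1}^m72^{-l}\|b_l\|$. The terms with $j\ge2$ involve only coefficients of order less than $m$, so (3) gives
$$S_m\le\frac1{72}+\frac12S_m+\frac1{12}\sum_{j\ge2}(6S_{m-1})^j.$$
If $S_{m-1}\le1/24$, the last sum is at most $1/12$, and hence $S_m\le1/24$. By induction, $\|a_m\|\le72^m$ for all $m$. ∎

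## 3. The curvature as a holomorphic map

Fix $s<\beta<1$ and $0<\theta<1$. Put $\gamma=\beta-s$ and $\mathcal Y=C^\gamma(\overline D_2;\mathbb C)$.

We use the following standard fact: a bounded map from an open subset of a Banach space into $\mathcal Y$ is holomorphic if all its point evaluations are. To see this, apply Cauchy's estimates after composing with the functionals $y\mapsto y(x)$ and $y\mapsto(y(x)-y(x'))/|x-x'|^\gamma$, which determine the norm.

Let $\mathcal K$ be the space of holomorphic functions $k$ on
$$\mathcal U=\{(W,Z)\in\mathbb C^N\times\mathbb C^N:\ |W|<10,\ |Z|<10,\ |\operatorname{Im}Z|<\theta|\operatorname{Re}Z|\}$$
that are even in $Z$ and have finite norm $\|k\|=\sup_{\mathcal U}|Z|^{N+s}|k|$.

Let $k\in\mathcal K$ have associated kernel $K$. For $\phi\in C^{1,\beta}(\overline B_4;\mathbb C^N)$, put $\Psi=\mathrm{id}+\phi$ and define
$$\mathcal H_k(\phi)(X)=\lim_{\varepsilon\to0}\int_{B_4\setminus B_\varepsilon(X)}\operatorname{sgn}(y_N)\,K(\Psi(X),\Psi(Y))\det D\Psi(Y)\,dY,\qquad X\in\overline D_2.$$
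This expression is linear in $k$.

**Lemma 5.** *Let $\delta=\theta/10$. The limit exists uniformly for $\|\phi\|_{C^{1,\beta}}<\delta$ and $X\in\overline D_2$. On this ball, $\mathcal H_k$ is a holomorphic map into $\mathcal Y$, and*
$$\|\mathcal H_k(\phi)\|_{\mathcal Y}\le C(N,s,\beta,\theta)\|k\|.$$
*If $\phi$ is real and $\sigma_E(\Psi(Y))=\operatorname{sgn}y_N$ almost everywhere in $B_4$, then*
$$\mathcal H_k(\phi)(X)=\mathrm{p.v.}\int_{\Psi(B_4)}\sigma_E(Y)K(\Psi(X),Y)\,dY,\tag{5}$$
*where the principal value may be taken with the balls of any smooth Riemannian metric.*

*Proof.* Assume $\|k\|=1$. For real $Z$ with $0<|Z|\le8$, the set $\{|W'|<10,\ |Z'-Z|<2\delta|Z|\}$ lies in $\mathcal U$. On the convex set $Q_Z=\{|W'|\le5,\ |Z'-Z|\le\delta|Z|\}$, Cauchy's estimates therefore give
$$|k|+|\nabla_Wk|+|Z|\,|\nabla_Zk|\le C|Z|^{-N-s}.\tag{6}$$
The argument of $k$ in $K(\Psi(X),\Psi(Y))$ belongs to $Q_{Y-X}$.

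First consider the integral over $B_4\setminus B_1(X)$. By (6), the integrand and its $X$-gradient are bounded where $|X-Y|\ge1/2$. Also, $|B_1(X)\triangle B_1(X')|\le C|X-X'|$. So this part has bounded Lipschitz norm.

For $0<|Z|<1$, let $I(X,Z)=K(\Psi(X),\Psi(X+Z))\det D\Psi(X+Z)$. Since $k$ is even in its second argument,
$$I(X,\pm Z)=k(W_\pm,M_\pm Z)\,J_\pm,$$
where
$$W_\pm=\frac{\Psi(X)+\Psi(X\pm Z)}2,\qquad M_\pm=\int_0^1D\Psi(X\pm\lambda Z)\,d\lambda,\qquad J_\pm=\det D\Psi(X\pm Z).$$
Each of these three quantities changes by at most $C|Z|^\beta$ when the sign is reversed. Each changes by at most $C|X-X'|^\beta$ when $X$ is replaced by $X'$. By (6), the difference $\widetilde I(X,Z)=I(X,Z)-I(X,-Z)$ thus satisfies
$$
\begin{aligned}
|\widetilde I(X,Z)|&\le C|Z|^{\beta-N-s},\\
|\widetilde I(X,Z)-\widetilde I(X',Z)|&\le C|Z|^{-N-s}\min\{|Z|,|X-X'|\}^\beta .
\end{aligned}
$$

The integral over $B_1(X)\setminus B_\varepsilon(X)$ equals the integral of $\widetilde I$ over $\{\varepsilon<|Z|<1,\ z_N>0\}$. By the first bound, it converges uniformly. Integrating the second bound gives $C|X-X'|^\gamma$. This proves the estimate in $\mathcal Y$. For fixed $X$, the truncated integrals are holomorphic in $\phi$, so their uniform limit is too. Hence $\mathcal H_k$ is holomorphic.

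To prove (5), change variables on its right side. The excised ball becomes $\{\varrho(Z)<\varepsilon\}$, where
$$\varrho(Z)=\operatorname{dist}(\Psi(X),\Psi(X+Z))=|\Gamma Z|+O(|Z|^{1+\beta}),\qquad\varrho(Z)\ge c|Z|,$$
for an invertible matrix $\Gamma$. This set differs from the ellipsoid $\{|\Gamma Z|<\varepsilon\}$ by a set of measure $O(\varepsilon^{N+\beta})$, on which the integrand is $O(\varepsilon^{-N-s})$. We may therefore excise the ellipsoid instead. The ellipsoid is symmetric under $Z\mapsto-Z$ and $\widetilde I$ is integrable, so the limit is $\mathcal H_k(\phi)(X)$. ∎

Fix a real $\eta\in C_c^\infty(-1,1)$ with $\eta=1$ near $0$. For $0<\rho\le1/2$, let
$$\mathcal X_\rho=\{v\in C^{1,\beta}(\mathbb R^n;\mathbb C):\operatorname{supp}v\subset\overline D_\rho\},$$
with the $C^{1,\beta}$ norm. Since $v$ and $\nabla v$ vanish on $\partial D_\rho$,
$$\|v\|_{C^1}\le C\rho^\beta\|v\|_{\mathcal X_\rho}.\tag{7}$$

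**Lemma 6.** *Let $k_0\in\mathcal K$ be independent of $W$, with $k_0(Z)\ge\Lambda^{-1}|Z|^{-N-s}$ for real $Z$. For $v\in\mathcal X_\rho$, put $V(X)=\eta(x_N)v(x)e_N$ and*
$$Lv(x)=\int_{D_1}\big(2v(x)-v(x+z)-v(x-z)\big)k_0(z,0)\,dz.$$
*There are $A,C,\rho_0>0$, depending only on $N,s,\beta,\theta,\Lambda$ and an upper bound for $\|k_0\|$, such that for $\rho\le\rho_0$,*
$$\|D\mathcal H_{k_0}(0)V-Lv\|_{\mathcal Y}\le C\rho^\beta\|v\|_{\mathcal X_\rho},\tag{8}$$
$$\|v\|_{\mathcal X_\rho}\le A\|Lv\|_{\mathcal Y}.\tag{9}$$
*In particular, by (8) and Lemma 5, $L:\mathcal X_\rho\to\mathcal Y$ is bounded.*

*Proof of (8).* The truncated integrals are holomorphic in $\phi$ and converge uniformly, so we may differentiate before letting $\varepsilon\to0$. The derivative of the integrand at $\phi=0$ in the direction $V$ is $\operatorname{sgn}(y_N)\,\partial_{y_N}q(Y)$, where
$$q(Y)=k_0(Y-X)\big(\eta(y_N)v(y)-v(x)\big).$$
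Apply the divergence theorem in the upper and lower halves of $B_4\setminus B_\varepsilon(X)$. With $\nu$ the unit normal of each sphere, the result is
$$-2\int_{D_4\setminus D_\varepsilon(x)}q(y,0)\,dy+\int_{\partial B_4}q\,|\nu_N|-\int_{\partial B_\varepsilon(X)}q\,|\nu_N|.$$
In the last integral, pair antipodal points. Since $k_0$ is even and $v(x+z)+v(x-z)-2v(x)=O(|z|^{1+\beta})$, this integral is $O(\varepsilon^{\gamma})$. Consequently
$$\big(D\mathcal H_{k_0}(0)V-Lv\big)(x)=2\int_{D_4\setminus D_1(x)}(v(x)-v(y))\,k_0(y-x,0)\,dy-v(x)\int_{\partial B_4}k_0(Y-X)|\nu_N|.$$
Neither integral is singular, and the Lipschitz norm of the right side on $\overline D_2$ is at most $C\|v\|_{C^1}$. Now use (7).

*Proof of (9).* This is a Schauder estimate of a known type (see [DK]); we include a short proof. We may assume that $v$ is real. Regarded as a function on $\mathbb R^n$, $Lv$ is supported in $\overline D_{3/2}$, so $\|Lv\|_{C^\gamma(\mathbb R^n)}\le C\|Lv\|_{\mathcal Y}$.

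For $j\ge1$, let $v_j$ be the real Littlewood–Paley piece of $v$ with frequencies $2^{j-1}\le|\xi|\le2^{j+1}$. Choose an even Schwartz function $\psi\ge0$ with $\int\psi=1$ and $\operatorname{supp}\widehat\psi\subset D_{1/2}$. Put $\psi_j=2^{jn}\psi(2^j\cdot)$. Then
$$\psi_j*v_j=0,\qquad\psi_j(z)\le C2^{-j(1+s)}|z|^{-N-s}.$$
After changing the sign of $v$ if necessary, choose $x_0$ with $v_j(x_0)=\|v_j\|_\infty$. The function $d(z)=2v_j(x_0)-v_j(x_0+z)-v_j(x_0-z)$ takes values in $[0,4\|v_j\|_\infty]$. Splitting the integral at $|z|=1$ and using the lower bound on $k_0$, we get
$$2\|v_j\|_\infty=\int d(z)\psi_j(z)\,dz\le C2^{-j(1+s)}\big(Lv_j(x_0)+\|v_j\|_\infty\big).$$

Since $L$ commutes with convolutions, $\|Lv_j\|_\infty\le C2^{-j\gamma}\|Lv\|_{\mathcal Y}$. For $j$ larger than a constant, we absorb the last term and obtain
$$\|v_j\|_\infty\le C2^{-j(1+\beta)}\|Lv\|_{\mathcal Y}.$$
The remaining low-frequency pieces are bounded by $C\|v\|_\infty$. The Littlewood–Paley characterization of $C^{1,\beta}$ gives
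$$\|v\|_{C^{1,\beta}}\le C\big(\|Lv\|_{\mathcal Y}+\|v\|_\infty\big).$$
By (7), the last term can be absorbed when $\rho\le\rho_0$. ∎

## 4. Proof of Theorem 3

In this section $C$ and the constants in $O(\cdot)$ depend only on $N,s,\beta,\Lambda$. Let $\kappa>0$ be small, depending only on the same quantities, and put
$$\rho=\kappa^{1/\beta},\qquad r=\kappa^{2/s}.$$
Thus $r\le r^\beta\le r^s=\kappa^2$.

**Step 1. Rescaling.** Let $\theta=1/(2\Lambda)$. By (1), the Taylor series of $k$ at a real point $(W,Z)$ represents $k$ near that point. It converges for complex $(W',Z')$ with $|W'-W|<\theta$ and $|Z'-Z|<\theta|Z|$, and its sum is bounded by $4^N\Lambda|Z|^{-N-s}$. These series extend $k$ holomorphically to
$$\{|\operatorname{Re}W|<1,\ |\operatorname{Im}W|<\theta,\ |\operatorname{Re}Z|<2,\ |\operatorname{Im}Z|<\theta|\operatorname{Re}Z|\}.$$
The extension is even in $Z$ and bounded by $C|Z|^{-N-s}$. Put
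$$u_r(x)=\frac{u(rx)}r,\qquad E_r=\frac Er,\qquad k_r(W,Z)=r^{N+s}k(rW,rZ),\qquad k_0(Z)=k_r(0,Z).$$
The hypotheses on $u$, and Cauchy's estimate in $W$, give
$$\|u_r\|_{C^{1,\beta}(\overline D_4)}\le C\kappa^2,\qquad\|k_0\|\le C,\qquad\|k_r-k_0\|\le Cr\le C\kappa^2.\tag{10}$$
The kernel $k_0$ satisfies the hypotheses of Lemma 6 uniformly in $r$. Let $L$ be the corresponding operator. The constants $A$ and $\rho_0$ do not depend on $\kappa$, and we take $\kappa$ so small that $\rho\le\rho_0$.

Let $\Psi_0(X)=X+u_r(x)e_N$ and $\Omega=\Psi_0(B_4)$. For small $\kappa$ we have $B_{7/2}\subset\Omega\subset B_5\subset B_{1/r}$. With $K_r$ the kernel associated with $k_r$, define
$$R(X)=\int_{B_{1/r}\setminus\Omega}\sigma_{E_r}(Y)K_r(X,Y)\,dY.$$
If $|\operatorname{Re}X|<5/2$ and $|\operatorname{Im}X|<\theta$, then $|\operatorname{Re}(Y-X)|>1$ throughout the domain of integration. So $R$ is holomorphic on this complex set, and $|R|\le C\int_{|Z|>1}|Z|^{-N-s}\,dZ\le C$ there.

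For $x\in\overline D_2$ and $X=(x,u_r(x))$, equation (2) becomes
$$\mathrm{p.v.}\int_\Omega\sigma_{E_r}(Y)K_r(X,Y)\,dY+R(X)-r^sf(rX,\nabla u_r(x))=0.\tag{11}$$

**Step 2. A holomorphic family of equations.** Fix a real $\chi_1\in C_c^\infty(D_1)$ with $\chi_1(0)=1$, and set
$$\chi=\chi_1(\cdot/\rho),\qquad\tau=\kappa^2/\|\chi\|_{C^{1,\beta}},\qquad\Phi_t(x)=x+\chi(x)t.$$
For $t\in\mathbb C^n$ with $|t|<\tau$ and $v\in\mathcal X_\rho$ with $\|v\|<\kappa$, define
$$
\begin{aligned}
\phi_{t,v}(X)&=u_r(x)e_N+\eta(x_N)\big(\chi(x)t,\ v(x)\big),\\
P_{t,v}(x)&=(x,0)+\phi_{t,v}(x,0)=\big(\Phi_t(x),\ u_r(x)+v(x)\big),\\
p_{t,v}(x)&=(D\Phi_t(x))^{-T}\,\nabla(u_r+v)(x).
\end{aligned}
$$
Let $V=\eta ve_N$, as in Lemma 6. By (7), (10) and the choice of $\tau$,
$$\|\phi_{t,v}-V\|_{C^{1,\beta}}\le C\kappa^2,\qquad\|P_{t,v}-(\cdot,0)\|_{C^1(\overline D_2)}\le C\kappa^2,\qquad\|p_{t,v}\|_{C^\beta(\overline D_2)}\le C\kappa.\tag{12}$$
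In particular, $\|\phi_{t,v}\|_{C^{1,\beta}}\le C\kappa<\delta/2$ for small $\kappa$. Consider
$$\mathcal F(t,v)=\mathcal H_{k_r}(\phi_{t,v})+R(P_{t,v})-r^sf(rP_{t,v},p_{t,v}).$$
The arguments of $R$ and $f$ stay a fixed distance inside their domains of holomorphy. By Lemma 5 and the fact recalled at the start of Section 3, $\mathcal F$ is holomorphic with values in $\mathcal Y$.

**Step 3. Sliding the surface along itself.** For real $t\in D_\tau$, the map $\Phi_t$ is a diffeomorphism of $\mathbb R^n$ equal to the identity outside $D_\rho$. Define
$$v(t)=u_r\circ\Phi_t-u_r\in\mathcal X_\rho .$$
By (10), $\|v(t)\|\le C\kappa^2<\kappa$. We claim that
$$\mathcal F(t,v(t))=0\qquad\text{for all }t\in D_\tau.\tag{13}$$

Let $\Psi=\mathrm{id}+\phi_{t,v(t)}$. Writing $\eta=\eta(y_N)$ and $\chi=\chi(y)$, we have
$$\Psi_0^{-1}\Psi(Y)=\Big(y+\eta\chi t,\ \ y_N+u_r(y)+\eta\,v(t)(y)-u_r(y+\eta\chi t)\Big).$$
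This map is $C^1$-close to the identity and equals the identity outside a compact subset of $B_4$. It is therefore a diffeomorphism of $B_4$, so $\Psi(B_4)=\Omega$.

Its last component is strictly increasing in $y_N$. By the definition of $v(t)$, that component vanishes at $y_N=0$. Hence $\sigma_{E_r}(\Psi(Y))=\operatorname{sgn}y_N$ for $y_N\ne0$. Finally,
$$P_{t,v(t)}=(\Phi_t,\,u_r\circ\Phi_t),\qquad p_{t,v(t)}=(\nabla u_r)\circ\Phi_t .$$
By (5), the value of $\mathcal F(t,v(t))$ at $x\in\overline D_2$ is the left side of (11) at the point $\Phi_t(x)\in\overline D_2$. This proves (13).

**Step 4. Conclusion.** We expand $\mathcal F$ for complex $(t,v)$, measuring errors in $\mathcal Y$. Use, in order, Lemma 5 with (10), Taylor's formula with Cauchy's estimates and (12), and finally (8) with $\rho^\beta=\kappa$. This gives
$$
\begin{aligned}
\mathcal H_{k_r}(\phi_{t,v})&=\mathcal H_{k_0}(\phi_{t,v})+O(\kappa^2)\\
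&=\mathcal H_{k_0}(0)+D\mathcal H_{k_0}(0)V+O(\kappa^2)\\
&=\mathcal H_{k_0}(0)+Lv+O(\kappa^2).
\end{aligned}
$$
By (12) and Cauchy's estimates for $R$ and $f$,
$$R(P_{t,v})=R(\cdot,0)+O(\kappa^2),\qquad r^sf(rP_{t,v},p_{t,v})=O(\kappa^2).$$
Thus $\mathcal F(t,v)=y_0+Lv+O(\kappa^2)$, where $y_0\in\mathcal Y$ does not depend on $(t,v)$. By (13), $\mathcal F(0,0)=0$, so $y_0=O(\kappa^2)$.

The holomorphic map $G(t,v)=Lv-\mathcal F(t,v)$ therefore satisfies $\|G\|\le C\kappa^2$. Fix $\kappa$ so small that, in addition to the earlier requirements, $C\kappa^2\le\kappa/(12A)$. By (9) and (13), Lemma 4 applies to $v(t)$.

Since $\chi(0)=1$ and $u_r(0)=0$, evaluation at $x=0$ gives $v(t)(0)=u_r(t)$. Hence $u_r$ is smooth in $D_{\tau/2}$ and
$$|\partial_e^mu_r|\le(72/\tau)^m\,m!\quad\text{in }D_{\tau/2}.$$
The numbers $r$ and $\tau$ depend only on $N,s,\beta,\Lambda$, so scaling back gives the stated estimate. Polarization gives bounds of the same form for mixed derivatives, and Taylor's formula gives analyticity. ∎

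## 5. Proofs of Theorem 1 and Corollary 2

We may assume $\beta<1$. Fix a point of $\partial E\cap U$. Choose analytic coordinates centered there, defined near $\overline B_3$, in which $E\cap B_1$ is the subgraph of a function $u\in C^{1,\beta}(\overline D_1)$ with $u(0)=0$ and $\nabla u(0)=0$. In setting (a), a rigid motion and a dilation suffice.

In these coordinates, $F(X,\nu)$ is an analytic function of $(X,\nabla u)$. To apply Theorem 3, we must verify (1) and show that the integral over $M\setminus B_1$ is analytic in $X$ near $0$. That integral can then be included in $f$.

### 5.1. Euclidean space

The function $k(Z)=a(Z/|Z|)|Z|^{-N-s}$ satisfies (1), by homogeneity and compactness of the sphere. For the same reason it extends holomorphically to a cone $\{|\operatorname{Im}Z|<\theta|\operatorname{Re}Z|\}$, with $|k|\le C|Z|^{-N-s}$. Therefore
$$X\longmapsto\int_{\mathbb R^N\setminus B_1}\sigma_E(Y)\,k(Y-X)\,dY$$
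is holomorphic and bounded near $0\in\mathbb C^N$. This proves Theorem 1 in setting (a). Only the bound $|\sigma_E|\le1$ was used outside $B_1$, so the resulting analytic estimates do not depend on $E\setminus B_1$.

*Proof of Corollary 2.* In part 1, the boundary is smooth outside a set of the stated size by [CRS, BFV, SV]. In part 2, $u$ is smooth in $O$ by [CC]. At smooth points a minimizer satisfies $H_E=0$ [CRS], so Theorem 1 applies. Part 3 follows from the identity theorem for analytic functions. ∎

### 5.2. Analytic manifolds

Write $K_M$ for the kernel in setting (b), and $d$ for the Riemannian distance. From now on $t$ denotes time. The standard Gaussian lower bound for the heat kernel [LY] gives $K_M(p,q)\ge c\,d(p,q)^{-N-s}$.

Let $\chi\in C_c^\infty(B_3)$ be real. For small $\zeta=(b,Q)\in\mathbb R^N\times\mathbb R^{N\times N}$, let $\Theta_\zeta$ be the diffeomorphism of $M$ given in the chart by
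$$\Theta_\zeta(X)=X+\chi(X)(b+QX),$$
and equal to the identity elsewhere.

**Lemma 7.** *There are $c,C>0$ such that, for all $p\ne q$ in $M$, the function $\zeta\mapsto K_M(\Theta_\zeta p,\Theta_\zeta q)$ extends holomorphically to the complex ball $|\zeta|<c$ and is bounded there by $C\,d(p,q)^{-N-s}$.*

*Proof.* Let $\Delta_\zeta$ be the Laplacian of $\Theta_\zeta^*g$, and let $J_\zeta\,dV_g$ be its volume measure. Since $g$ is analytic, $J_\zeta$ and the coefficients of $\Delta_\zeta$ extend holomorphically to small complex $\zeta$. They are smooth on $M$, with each derivative bounded uniformly in $\zeta$. As $\zeta\to0$, they converge smoothly to $1$ and to the coefficients of $\Delta_g$, respectively. All estimates below are uniform for $|\zeta|<c$, with $c$ small.

*Short times.* The operators $\Delta_\zeta:H^2\to L^2$ form a small holomorphic perturbation of $\Delta_g$. By the Neumann series for the resolvent, they generate analytic semigroups $T_t=e^{t\Delta_\zeta}$ on $L^2(M,dV_g)$. These depend holomorphically on $\zeta$ and satisfy $\|\Delta_\zeta^mT_t\|\le C_mt^{-m}$ for $0<t\le1$; see [Ka, Chapter IX, §2].

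Elliptic estimates and the Gagliardo–Nirenberg inequality give $\|\nabla^jT_t\|_{L^2\to L^\infty}\le Ct^{-N/4-j/2}$ for $j=0,1$. The same bounds hold for the adjoint. Writing $T_t=T_{t/2}T_{t/2}$, we see that the kernel $h_t^\zeta$ of $T_t$ with respect to $dV_g$ satisfies
$$|h_t^\zeta|+\sqrt t\,|\nabla_{p,q}h_t^\zeta|\le Ct^{-N/2},\qquad0<t\le1.\tag{14}$$

To obtain decay off the diagonal, we use Davies' exponential weights [Da]. Suppose that $d=d(p,q)\ge\sqrt t$, and let $\omega=\mu\,d(\cdot,q)$ with $\mu>0$. We can write $\Delta_\zeta=\operatorname{div}(\mathsf a\nabla)+\mathsf b\cdot\nabla$, with $|\mathsf a-I|\le1/2$ and $\mathsf b$ bounded. Integration by parts and Young's inequality then give
$$\frac d{dt}\|e^\omega T_tw\|_2^2\le C_1(1+\mu^2)\|e^\omega T_tw\|_2^2.$$
Take $w=1_{B_\ell(q)}$, where $B_\ell(q)$ is a geodesic ball and $\ell\le d/4$. Integrate in time, and then choose $\mu=d/(2C_1t)$. This yields
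$$\|T_tw\|_{L^2(B_\ell(p))}\le Ce^{-c_1d^2/t}\|w\|_2 .$$
So the mean of $h_t^\zeta$ over $B_\ell(p)\times B_\ell(q)$ has modulus at most $C\ell^{-N}e^{-c_1d^2/t}$. By (14),
$$|h_t^\zeta(p,q)|\le C\ell^{-N}e^{-c_1d^2/t}+C\ell\,t^{-(N+1)/2}.$$
Put $c_2=c_1/(N+1)$ and $\ell=\frac14\sqrt t\,e^{-c_2d^2/t}$. Then
$$|h_t^\zeta(p,q)|\le Ct^{-N/2}e^{-c_2d(p,q)^2/t},\qquad0<t\le1.\tag{15}$$
When $d(p,q)<\sqrt t$, this bound follows directly from (14).

*Long times.* Since $\Delta_\zeta1=0$, the operator $T_1$ is block triangular with respect to $L^2=\mathbb C1\oplus1^\perp$. Its first diagonal block is $1$. The second has norm at most some fixed number less than $1$: at $\zeta=0$ this is the spectral gap, and it persists for small $\zeta$ by continuity. Hence $\|T_t\|_{L^2\to L^2}\le C$ for all $t\geq0$. From $T_t=T_{1/2}T_{t-1}T_{1/2}$ we get
$$|h_t^\zeta|+|\nabla_{p,q}h_t^\zeta|\le C,\qquad t\ge1.\tag{16}$$

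*The extension.* For fixed $t,p,q$, the value $h_t^\zeta(p,q)$ is the limit, uniformly in $\zeta$, of the means of $h_t^\zeta$ over $B_\ell(p)\times B_\ell(q)$ as $\ell\to0$. These means are holomorphic in $\zeta$, so $h_t^\zeta(p,q)$ is too. For real $\zeta$,
$$h_t^\zeta(p,q)=h_t(\Theta_\zeta p,\Theta_\zeta q)\,J_\zeta(q).$$
The required extension is therefore $J_\zeta(q)^{-1}\int_0^\infty h_t^\zeta(p,q)\,t^{-1-s/2}\,dt$. Its bound follows from (15) and (16). ∎

*Proof of Theorem 1 in setting (b).* Let $j=\sqrt{\det g}$ in the chart. Multiply the curvature equation by $j(X)$. The integral over $B_1$ then takes the form (2), with the symmetric kernel
$$K(X,Y)=j(X)K_M(X,Y)j(Y).$$
The function $k(W,Z)=K(W-Z/2,W+Z/2)$ is even in $Z$ and satisfies the lower bound in (1).

For the derivative bounds, take $\chi=1$ on $B_2$. Fix $W\in B_1$ and $0<|Z|<2$, and let $X=W-Z/2$ and $Y=W+Z/2$. Then
$$K(\Theta_\zeta X,\Theta_\zeta Y)=k(W+b+QW,\ Z+QZ).$$
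Substitute $Q=zZ^T/|Z|^2$ and $b=w-QW$. Lemma 7 shows that $(w,z)\mapsto k(W+w,Z+z)$ extends holomorphically to $\{|w|<c',\ |z|<c'|Z|\}$, with bound $C|Z|^{-N-s}$. The constants do not depend on $(W,Z)$. Cauchy's estimates give (1).

For the exterior integral, apply Lemma 7 again, now with $\chi\in C_c^\infty(B_1)$, $\chi(0)=1$, $p=0$ and $Q=0$. It shows that $b\mapsto K_M(b,q)$ is holomorphic and bounded near $0$, uniformly for $q\in M\setminus B_1$. Hence
$$\int_{M\setminus B_1}\sigma_E(q)K_M(X,q)\,dV_g(q)$$
is analytic near $X=0$. Theorem 3 now applies. ∎
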